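\documentclass[]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}
\usepackage{sectsty}
\usepackage[hidelinks]{hyperref}

\sectionfont{\scshape\centering\fontsize{11}{14}\selectfont}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathsf{Z}}
\newcommand{\n}{\mathsf{n}}
\newcommand{\Sec}{\mathfrak{S}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{\large \bf A Lee--Yang Theorem for Coulomb Gases and $\beta$-Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

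\begin{document}

\maketitle

\begin{abstract}
We prove that for $0<\beta\le 2$ the two-dimensional Coulomb gas in an arbitrary external field is strongly Rayleigh: the joint generating polynomial of the numbers of particles in disjoint sets has no zeros when all its variables lie in the upper half-plane. This includes every $\beta$-ensemble on the line or the circle with $\beta\le 2$, and the bound on $\beta$ is sharp. It follows that these point processes are negatively associated and that the number of particles in any Borel set is a sum of independent Bernoulli variables, exactly as in the determinantal case $\beta=2$. The proof is a maximum principle in which $\beta$ plays the role of time. On the line we also prove a zero-free theorem valid for every $\beta>0$, which shows that interval counts are Bernoulli sums and that mean characteristic polynomials have only real zeros. Finally, for the one-component plasma on the sphere with $\beta\le2$, we establish the perimeter law for the number variance, a local central limit theorem, and the Jancovici--Lebowitz--Manificat law in the moderate deviation regime.
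\end{abstract}

\tableofcontents

\section{Introduction}

Averages over random matrix ensembles tend to have their zeros in very particular places. The oldest example is Heine's formula, by which the mean characteristic polynomial of a unitarily invariant ensemble is an orthogonal polynomial and so has real zeros. More recently it was found in \cite{CMOS} that the moments of the Gaussian, Laguerre and Jacobi unitary ensembles, suitably normalised and viewed as functions of the exponent, vanish only on a vertical line. The same was proved for the generalized Cauchy ensemble in \cite{ABGS}, where the question of multi-point correlators was also raised. These results are derived from orthogonal polynomials, and the method is tied to special values of the inverse temperature $\beta$.

All multi-point correlators of a particle system $x_1,\dots,x_N$ are contained in the functional $g\mapsto\E\prod_j g(x_j)$. At $\beta=2$ its zeros, now in the variable $g$ rather than in an exponent, are also constrained, and for every weight: it does not vanish if $g$ takes values in an open half-plane. This property of Lee--Yang type \cite{LY} is known as the \emph{strong Rayleigh property} \cite{BBL}. It accounts for two of the most useful features of determinantal processes, namely negative association \cite{Lyons} and the representation of particle counts as sums of independent Bernoulli variables \cite{HKPV}. We show that it holds on the whole range $0<\beta\le2$, both on the line and in the plane, although no determinantal structure is available there.

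The closest earlier results known to us are as follows. The case $\beta=2$ is contained in \cite{BBL}. The case $\beta=1$ on the real line follows from Purbhoo's theorem on the totally nonnegative Grassmannian \cite{Purbhoo}. For $0<\beta\le 2$, the work of Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} gives log-concavity of the generating polynomial. That property is strictly weaker, and in general it yields negative correlation only up to a factor of $2$, see \cite{BH}. Lee--Yang zeros of counting statistics at $\beta=2$, with consequences for $\beta=4$, were studied in \cite{FL}. The value $\beta=2$ is also known to be a threshold in other respects. Jancovici's expansion \cite{Jancovici} indicates that the planar pair correlation begins to oscillate there, and the corresponding transition for the $\mathsf{Sine}_\beta$ process was recently proved in \cite{Assiotis}. For recent progress on the existence of the infinite planar gas when $\beta\le2$ we refer to the introduction of \cite{CL}.

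We obtain two further results. The first concerns the line and the circle, where a weaker zero-free theorem survives at \emph{every} $\beta>0$ (Theorem \ref{LineTheorem}). It implies that the number of particles in an interval is always a Bernoulli sum. It also implies that the real zeros in Heine's formula persist for all $\beta$ and all weights.

The second concerns charge fluctuations in two dimensions. It is a long-standing prediction \cite{MY,JLM} that the number of particles in a disc of radius $R$, measured in units of the interparticle distance, has variance of order $R$. It is further predicted in \cite{JLM} that a deviation of size $R^\alpha$ with $\frac12<\alpha<1$ has probability $\exp(-R^{2\alpha-1+o(1)})$. Away from $\beta=2$, the best variance bound we are aware of is Lebl\'e's \cite{Leble}, which improves on $R^2$ by a logarithmic factor and holds for all $\beta$. Very large deviations are treated in \cite{Thoma}. We prove both predictions for the gas on the sphere when $\beta\le2$, at all scales (Theorem \ref{SphereTheorem}). We do not treat the planar gas for $\beta>2$, or deviations with $\alpha\ge1$.

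Two definitions are needed for the main statement.

\paragraph{Coulomb Gases.} Let $\beta>0$, $N\ge1$, and let $\mu$ be a finite positive Borel measure on $\C$. We consider the probability measure
\begin{equation}\label{gas}
\frac{1}{T}\prod_{1\le i<j\le N}|x_i-x_j|^\beta\,\prod_{j=1}^N\mu(dx_j)
\end{equation}
on $\C^N$. The only assumption is that the normalising constant satisfies $0<T<\infty$. We write $\E$ for the expectation and $\n(A)=\#\{j:x_j\in A\}$. The choice $\mu=e^{-V}d^2x$ gives the two-dimensional one-component plasma, and measures on $\R$ or on the unit circle give the $\beta$-ensembles, see \cite{Forrester}. In particular,
\begin{equation}\label{cauchy}
\mu(dx)=(1+x^2)^{-s-\frac\beta2(N-1)-1}\,dx,\qquad x\in\R,\quad s>-\tfrac12,
\end{equation}
gives the generalized Cauchy $\beta$-ensemble, which for $\beta=2$ is the ensemble of \cite{ABGS}.

\paragraph{The Strong Rayleigh Property.} A polynomial is \emph{stable} if it does not vanish when all its variables have positive imaginary part. The gas \eqref{gas} is \emph{strongly Rayleigh} if
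\begin{equation}\label{pgf}
\E\left[z_1^{\n(A_1)}\cdots z_m^{\n(A_m)}\right]
\end{equation}
is stable for every Borel partition $A_1,\dots,A_m$ of $\C$. It is \emph{negatively associated} if, for every such partition, $\Cov(F,G)\le0$ whenever $F$ and $G$ are nondecreasing functions of disjoint subfamilies of $\n(A_1),\dots,\n(A_m)$.\\

Our main result is the following.

\begin{thm}\label{MainTheorem}
Let $0<\beta\le2$, and let $N$ and $\mu$ be arbitrary. Let $g=|g|e^{i\varphi}$ be a Borel function on $\C$ with $0<\E\prod_j|g(x_j)|<\infty$ and $\sup\varphi-\inf\varphi<\pi$. Then
\begin{equation*}
\E\left[\prod_{j=1}^Ng(x_j)\right]\ne0.
\end{equation*}
In particular, the gas \eqref{gas} is strongly Rayleigh. For every $\beta>2$ there is a measure $\mu$ on the unit circle for which the gas with $N=2$ is not strongly Rayleigh.
\end{thm}

The proof runs as follows. It suffices to treat measures $\mu$ with finitely many atoms, and we use induction on their number. A M\"obius transformation reduces the inductive step to a bound on the argument of the ratio of the partition functions with $N$ and $N-1$ particles. We maximise this argument over the masses \emph{and over the positions} of the atoms. Maximality in the masses shows that a certain real quadratic form is nonpositive on a hyperplane. Criticality in the positions shows that the same form vanishes on the complex vectors $\big((\zeta-x_j)^{-1}\big)_j$. Together these two facts force the derivative in $\beta$ to be nonnegative at the maximum. The worst case is therefore $\beta=2$, where the bound is elementary.

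Following zeros along a flow is an idea that goes back at least to de Bruijn \cite{deBruijn}. The vanishing of the quadratic form is a discrete version of the loop equation, or of the vanishing of a Hopf differential.

\paragraph{Organisation of the paper.} Section 2 introduces the discrete gas and the reduction to it. Section 3 contains the maximum principle. In Section 4 we prove Theorem \ref{MainTheorem} and derive its probabilistic consequences. Section 5 treats the line at arbitrary $\beta$, and Section 6 the fluctuations on the sphere.

\section{The discrete Coulomb gas}

Let $x=(x_1,\dots,x_M)$ be distinct points of $\C$, which we call \emph{sites}, and let $z\in\C^M$ be their \emph{activities}. For $S\subset\{1,\dots,M\}$ put
\begin{equation*}
\Delta_S(x)=\prod_{i<j,\ i,j\in S}|x_i-x_j|,\qquad z^S=\prod_{j\in S}z_j,
\end{equation*}
and for $0\le N\le M$ define
\begin{equation*}
\Z_N(x;z)=\Z_N(\beta,x;z)=\sum_{|S|=N}\Delta_S(x)^\beta z^S.
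\end{equation*}
Thus $\Z_0=1$ and $\Z_M$ is a monomial. We write $|z|$ and $e^{z}$ for the vectors obtained by applying these functions to each coordinate. For $0<a<\frac\pi2$ we use the sector
\begin{equation*}
\Sec_a=\{w\in\C\setminus\{0\}:|\arg w|\le a\},
\end{equation*}
which is closed under addition and under multiplication by positive numbers.

The first lemma sends one site to infinity. It expresses the same M\"obius covariance that relates the Cauchy and circular ensembles through the Cayley transform.

\begin{lem}\label{inversion}
Let $1\le N\le M-1$. For $j<M$ put $y_j=(x_j-x_M)^{-1}$ and $\tilde z_j=|x_j-x_M|^{\beta(N-1)}z_j$. Then
\begin{equation*}
\Z_N(x;z)=\Z_N(y;\tilde z)+z_M\,\Z_{N-1}(y;\tilde z).
\end{equation*}
\end{lem}

\begin{proof}
Let $d_j=|x_j-x_M|$. Since $|x_i-x_j|=|y_i-y_j|d_id_j$, for $M\notin S$ we have
\begin{equation}\label{mobius}
\Delta_S(x)=\Delta_S(y)\prod_{j\in S}d_j^{|S|-1},\qquad \Delta_{S\cup\{M\}}(x)=\Delta_S(y)\prod_{j\in S}d_j^{|S|}.
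\end{equation}
Use the first identity for $|S|=N$ and the second for $|S|=N-1$.
\end{proof}

Next we record the classical case.

\begin{lem}\label{beta2}
If $\beta=2$, $1\le N\le M$ and $z\in\Sec_a^M$, then $\Z_{N-1}(x;z)\neq0$ and $\Z_N(x;z)/\Z_{N-1}(x;z)\in\Sec_a$.
\end{lem}

\begin{proof}
By the Cauchy--Binet formula, $\Z_n=\det\mathbf G_n$ with $\mathbf G_n=\big(\sum_jz_jx_j^k\bar x_j^{\,l}\big)_{0\le k,l<n}$. For $n\le M$ the Hermitian part of $\mathbf G_n$ is positive definite, so $\mathbf G_n$ is invertible. Hence there is a monic polynomial $p$ of degree $N-1$ with $\sum_jz_jp(x_j)\bar x_j^{\,l}=0$ for $l<N-1$. A row operation then gives
\begin{equation*}
\frac{\Z_N}{\Z_{N-1}}=\sum_jz_jp(x_j)\bar x_j^{\,N-1}=\sum_jz_j|p(x_j)|^2.
\end{equation*}
This lies in $\Sec_a$, because $p$ cannot vanish at all $M\ge N$ sites.
\end{proof}

The last lemma transfers zero-free statements from the discrete gas to \eqref{gas}.

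\begin{lem}\label{approximation}
Let $\beta>0$ and let $\mu$ be carried by a Borel set $\mathfrak X\subset\C$. Let $g=|g|e^{i\varphi}$ be a Borel function on $\mathfrak X$, with $\varphi$ bounded and $0<\E\prod_j|g(x_j)|<\infty$. Suppose that for some $\tau>1$,
\begin{equation*}
\Z_N\Big(y;\big(e^{u_k+it\varphi(y_k)}\big)_{k\le M}\Big)\ne0
\end{equation*}
for all $M\ge N$, all distinct $y_1,\dots,y_M\in\mathfrak X$, all $u\in\R^M$ and all $t\in(-\tau,\tau)$. Then $\E\prod_jg(x_j)\ne0$.
\end{lem}

\begin{proof}
The function $h(t)=T\,\E\prod_j|g(x_j)|e^{it\varphi(x_j)}$ is entire and $h(0)>0$. Split the set $\mathfrak X_n=\{x\in\mathfrak X:|x|\le n,\ |g(x)|\le n\}$ into finitely many Borel cells of diameter at most $\varepsilon_n$, on each of which $\varphi$ oscillates by at most $\varepsilon_n$. Discard the cells of zero $|g|\mu$-mass. In the $k$-th remaining cell choose a point $y_k$, and let $e^{u_k}$ be its $|g|\mu$-mass.

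The function $h_n(t)=N!\,\Z_N\big(y;(e^{u_k+it\varphi(y_k)})_k\big)$ is obtained from the integral defining $h$ by restricting it to $\mathfrak X_n^N$ and replacing each variable by the representative of its cell, both in $\varphi$ and in the interaction. If $\varepsilon_n\to0$ sufficiently fast, then $h_n\to h$ locally uniformly. In particular there are at least $N$ cells for large $n$. The imaginary part of $t$ only changes the $u_k$, so $h_n$ has no zeros in the strip $|\re t|<\tau$. By Hurwitz's theorem neither does $h$, and so $h(1)\ne0$.
\end{proof}

\section{The maximum principle in $\beta$}

This section contains the main step of the argument. For a real symmetric matrix $\mathbf Q$ and vectors $v,w\in\C^M$ we write $\mathbf Q(v,w)=\sum_{i,j}Q_{ij}v_iw_j$, with no complex conjugation.

We begin with an inequality for quadratic forms. In the ideal case $\varepsilon=0$ it says that $\sum Q_{ij}\log|x_i-x_j|\ge0$. The error term is needed because the suprema we consider later need not be attained.

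\begin{prop}\label{formProp}
Let $M\ge2$, let $x_1,\dots,x_M\in\C$ be distinct, and put $L=\max_{i\ne j}\big|\log|x_i-x_j|\big|$. Let $0<\varepsilon\le\frac14$. Suppose that $\mathbf Q$ is a real symmetric $M\times M$ matrix with zero diagonal and $|Q_{ij}|\le K$, such that:
\begin{enumerate}[(i)]
\item $\displaystyle\sum_{j\ne i}\frac{Q_{ij}}{x_i-x_j}=0$ for every $i$;
\item for some $h\in\R^M$ we have $\mathbf Q(\xi,\xi)\le\varepsilon\|\xi\|^2$ for all $\xi\in\R^M$ orthogonal to $h$;
\item $\big|\sum_{i,j}Q_{ij}\big|\le\varepsilon$.
\end{enumerate}
Then, with a constant $C$ depending only on $M$ and $K$,
\begin{equation*}
\sum_{i\ne j}Q_{ij}\log|x_i-x_j|\ge-C\varepsilon\left(L+\log\frac1\varepsilon\right).
\end{equation*}
\end{prop}

\begin{proof}
For $\zeta\in\C\setminus\{x_1,\dots,x_M\}$ let $v_j=(\zeta-x_j)^{-1}$. We have $v_iv_j=(v_i-v_j)/(x_i-x_j)$ for $i\ne j$, so (i) gives
\begin{equation}\label{hopf}
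\mathbf Q(v,v)=2\sum_iv_i\sum_{j\ne i}\frac{Q_{ij}}{x_i-x_j}=0.
\end{equation}
Choose $\theta\in\R$ such that $\xi=\re(e^{i\theta}v)$ is orthogonal to $h$, and let $\xi'=\im(e^{i\theta}v)$. Multiplying \eqref{hopf} by $e^{2i\theta}$ and taking the real part, we get $\mathbf Q(\xi,\xi)=\mathbf Q(\xi',\xi')$. Therefore, by (ii),
\begin{equation}\label{Wbound}
W(\zeta):=\mathbf Q(v,\bar v)=\mathbf Q(\xi,\xi)+\mathbf Q(\xi',\xi')=2\mathbf Q(\xi,\xi)\le2\varepsilon\sum_j\frac1{|\zeta-x_j|^2}.
\end{equation}

We integrate $W$ over the disc $D=\{|\zeta-x_1|<\Lambda\}$, where $\Lambda=e^L/\varepsilon$. Let $i\ne j$. The mean of $v_i\bar v_j$ over the circle $|\zeta-x_i|=\rho$ equals $\rho^{-2}$ if $\rho>|x_i-x_j|$ and $0$ if $\rho<|x_i-x_j|$, as one sees by expanding $\bar v_j$ in a geometric series. Hence
\begin{equation*}
\int_{|\zeta-x_i|<\Lambda}v_i\bar v_j\,d^2\zeta=2\pi\log\frac\Lambda{|x_i-x_j|}.
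\end{equation*}
Moving the centre of the disc from $x_i$ to $x_1$ changes the domain within an annulus of area $4\pi\Lambda e^L$, on which $|v_i\bar v_j|\le4\Lambda^{-2}$. This changes the integral by $O(\varepsilon)$. Since the diagonal of $\mathbf Q$ vanishes, we obtain
\begin{equation}\label{Wexact}
\int_DW\,d^2\zeta=2\pi\log\Lambda\sum_{i,j}Q_{ij}-2\pi\sum_{i\ne j}Q_{ij}\log|x_i-x_j|+O(\varepsilon).
\end{equation}

For an upper bound let $r=\varepsilon e^{-L}$. On the disc $|\zeta-x_j|<r$ we have $|v_k|\le2e^L\le|v_j|$ for all $k\ne j$. Using the zero diagonal again, $|W|\le Ce^L|\zeta-x_j|^{-1}$ there, so these discs contribute at most $Ce^Lr=C\varepsilon$. By \eqref{Wbound}, the rest of $D$ contributes at most $4\pi M\varepsilon\log(2\Lambda/r)$. Thus
\begin{equation*}
\int_DW\,d^2\zeta\le C\varepsilon\left(L+\log\frac1\varepsilon\right).
\end{equation*}
The proposition follows from this, \eqref{Wexact} and (iii).
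\end{proof}

We now apply this to the ratio of two consecutive partition functions.

\begin{prop}\label{maxProp}
Fix $M\ge2$, $1\le N\le M$ and $0<a<\frac\pi2$. Suppose there is $c>0$ such that
\begin{equation}\label{apriori}
|\Z_n(\beta,x;z)|\ge c\,\Z_n(\beta,x;|z|),\qquad n\in\{N-1,N\},
\end{equation}
for all $\beta\in(0,2]$, all distinct $x_1,\dots,x_M\in\C$ and all $z\in\Sec_a^M$. Then $\Z_N/\Z_{N-1}\in\Sec_a$ for all such $\beta$, $x$ and $z$.
\end{prop}

\begin{proof}
\emph{Step 1: the argument and its derivatives.} Fix $\varphi\in[-a,a]^M$ and write $z=e^{u+i\varphi}$ with $u\in\R^M$. For a function $F$ of a subset $S$ put
\begin{equation*}
\langle F\rangle_n=\frac1{\Z_n(\beta,x;z)}\sum_{|S|=n}F(S)\Delta_S(x)^\beta z^S,\qquad n\in\{N-1,N\},
\end{equation*}
and let $\chi_j(S)$ be the indicator of $j\in S$. By \eqref{apriori}, $|\langle F\rangle_n|\le c^{-1}\max|F|$.

Let $\Theta(\beta,x,u)$ be the argument of $\Z_N/\Z_{N-1}$, defined by continuity along the path $e^{u+it\varphi}$, $0\le t\le1$, starting from the value $0$. It is a smooth function. It is also bounded, because the logarithmic derivative of $\Z_n$ along the path is $i\sum_j\varphi_j\langle\chi_j\rangle_n$. By Lemma \ref{beta2}, applied along the whole path,
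\begin{equation}\label{initial}
\Theta(2,x,u)\le a.
\end{equation}
We shall prove that $\Theta\le a$ for all $\beta\in(0,2]$. Replacing $\varphi$ by $-\varphi$ then gives $\Theta\ge-a$, which completes the proof.

Put
\begin{equation*}
p_j=\langle\chi_j\rangle_N,\qquad q_j=\langle\chi_j\rangle_{N-1},\qquad Q_{ij}=\im\big(\langle\chi_i\chi_j\rangle_N-\langle\chi_i\chi_j\rangle_{N-1}\big).
\end{equation*}
The matrix $\mathbf Q$ is real and symmetric, with $|Q_{ij}|\le2/c$ and
\begin{equation}\label{total}
\sum_{i,j}Q_{ij}=\im\big(N^2-(N-1)^2\big)=0.
\end{equation}
Differentiating $\im(\log\Z_N-\log\Z_{N-1})$, and writing $\partial_{x_i}$ for the holomorphic derivative, we find
\begin{align}
\partial_{u_j}\Theta&=\im(p_j-q_j)=Q_{jj},\label{du}\\
\partial_{u_i}\partial_{u_j}\Theta&=Q_{ij}-\im(p_ip_j-q_iq_j),\label{duu}\\
\partial_{x_i}\Theta&=\frac\beta2\sum_{j\ne i}\frac{Q_{ij}}{x_i-x_j},\label{dx}\\
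\partial_\beta\Theta&=\frac12\sum_{i\ne j}Q_{ij}\log|x_i-x_j|.\label{dbeta}
\end{align}

\emph{Step 2: a penalised maximum.} Suppose that $\Theta(\beta_0,x^0,u^0)>a$ at some point. Then $\beta_0<2$, and we can fix $\eta>0$ with $\Theta(\beta_0,x^0,u^0)-\eta(2-\beta_0)>a$. Let $\omega(t)=\sqrt{1+t^2}$, so that $|\omega'|\le1$ and $0<\omega''\le1$. For $\delta>0$ and $\beta\in[\beta_0,2]$ define
\begin{equation*}
\Pi(x,u)=\sum_j\omega(u_j)+\sum_{i<j}\omega\big(\log|x_i-x_j|\big),\qquad \Psi_\delta=\Theta-\eta(2-\beta)-\delta\,\Pi.
\end{equation*}
These functions are invariant under translations of $x$, and the sublevel sets of $\Pi$ are compact modulo translations. Since $\Theta$ is bounded, $\Psi_\delta$ attains its supremum $m(\delta)$ at some point $(\beta_\delta,x^\delta,u^\delta)$. For small $\delta$ we have $m(\delta)>a$, and so $\beta_\delta<2$ by \eqref{initial}. The right derivative of $\Psi_\delta$ in $\beta$ is then nonpositive at this point, that is,
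\begin{equation}\label{negative}
\partial_\beta\Theta(\beta_\delta,x^\delta,u^\delta)\le-\eta.
\end{equation}
As $\delta$ decreases to $0$, $m(\delta)$ increases to a finite limit. Evaluating $\Psi_{\delta/2}$ at the maximiser of $\Psi_\delta$ gives
\begin{equation}\label{penalty}
\delta\,\Pi(x^\delta,u^\delta)\le2\big(m(\delta/2)-m(\delta)\big)\longrightarrow0.
\end{equation}

\emph{Step 3: the conditions at the maximum.} From now on all quantities are evaluated at $(\beta_\delta,x^\delta,u^\delta)$, and constants $C$ depend only on $M$, $c$ and $\beta_0$. The first order condition in $u$ and \eqref{du} give
\begin{equation*}
|\im(p_j-q_j)|=|Q_{jj}|\le\delta.
\end{equation*}
The second order condition in $u$ and \eqref{duu} give, for real $\xi$,
\begin{equation*}
\mathbf Q(\xi,\xi)\le\delta\|\xi\|^2+\im\Big[\big((p-q)\cdot\xi\big)\big((p+q)\cdot\xi\big)\Big].
\end{equation*}
If $\xi$ is orthogonal to $h=\re(p-q)$, then $|(p-q)\cdot\xi|\le C\delta\|\xi\|$. Hence
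\begin{equation}\label{hyperplane}
\mathbf Q(\xi,\xi)\le C\delta\|\xi\|^2\qquad\text{for all real }\xi\perp h.
\end{equation}
Define a real symmetric matrix $\widetilde{\mathbf Q}$ with zero diagonal by
\begin{equation*}
\widetilde Q_{ij}=Q_{ij}-\frac\delta\beta\,\omega'\big(\log|x_i-x_j|\big),\qquad i\ne j.
\end{equation*}
By \eqref{dx}, the first order condition in $x$ says precisely that $\widetilde{\mathbf Q}$ satisfies condition (i) of Proposition \ref{formProp}. All entries of $\mathbf Q-\widetilde{\mathbf Q}$ are at most $C\delta$ in absolute value. So, by \eqref{hyperplane} and \eqref{total}, $\widetilde{\mathbf Q}$ also satisfies (ii) and (iii) with $\varepsilon=C\delta$.

We apply Proposition \ref{formProp} to $\widetilde{\mathbf Q}$ and use \eqref{dbeta}. Since $L\le\Pi$, for small $\delta$ we obtain
\begin{equation*}
\partial_\beta\Theta\ge\frac12\sum_{i\ne j}\widetilde Q_{ij}\log|x_i-x_j|-C\delta L\ge-C\delta\left(\Pi+\log\frac1\delta\right).
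\end{equation*}
By \eqref{penalty}, the right-hand side tends to $0$ with $\delta$. This contradicts \eqref{negative}.
\end{proof}

\section{Proof of the main result}

We first prove the discrete form of the theorem, which comes with an explicit lower bound.

\begin{prop}\label{discreteMain}
Let $0<\beta\le2$ and $0<a<\frac\pi2$. For all distinct $x_1,\dots,x_M\in\C$ and all $z\in\Sec_a^M$,
\begin{align}
|\Z_N(x;z)|&\ge(\cos a)^M\,\Z_N(x;|z|),&&0\le N\le M,\label{lower}\\
\Z_N(x;z)/\Z_{N-1}(x;z)&\in\Sec_a,&&1\le N\le M.\label{ratio}
\end{align}
\end{prop}

\begin{proof}
We use induction on $M$, for all $\beta\in(0,2]$ simultaneously. The case $M=1$ is trivial, so let $M\ge2$. The bound \eqref{lower} is clear for $N=0$ and $N=M$. For other $N$, Lemma \ref{inversion} gives $\Z_N(x;z)=A+z_MB$, where $A=\Z_N(y;\tilde z)$ and $B=\Z_{N-1}(y;\tilde z)$ involve $M-1$ sites and $\tilde z\in\Sec_a^{M-1}$. By the induction hypothesis $A/B\in\Sec_a$, and so
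\begin{equation*}
|A+z_MB|\ge|B|\,\re\left(\frac AB+z_M\right)\ge\cos a\,\big(|A|+|z_M||B|\big).
\end{equation*}
We bound $|A|$ and $|B|$ from below by the induction hypothesis and apply Lemma \ref{inversion} with the activities $|z|$. This gives \eqref{lower} for $M$ sites. Now \eqref{ratio} for $M$ sites follows from Proposition \ref{maxProp} with $c=(\cos a)^M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Multiplying $g$ by a constant of modulus one, we may assume that $\sup|\varphi|<\frac\pi2$. Choose $\tau>1$ with $\tau\sup|\varphi|<\frac\pi2$. By \eqref{lower}, Lemma \ref{approximation} applies, and so $\E\prod_jg(x_j)\ne0$. If $z_1,\dots,z_m$ lie in the open upper half-plane, then their arguments lie in an interval of length less than $\pi$. Taking $g=z_k$ on $A_k$ shows that \eqref{pgf} is stable.

For the last assertion let $N=2$ and let $\mu$ be the counting measure on $\{1,i,-1,-i\}$. The four adjacent pairs have weight $2^{\beta/2}$ and the two opposite pairs have weight $2^\beta$. Hence
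\begin{equation*}
\Cov\big(\n(\{1\}),\n(\{-1\})\big)=\frac{2^\beta}{2\cdot2^\beta+4\cdot2^{\beta/2}}-\frac14,
\end{equation*}
which is positive exactly when $\beta>2$. A strongly Rayleigh measure on $\{0,1\}^4$ has nonpositive covariances between distinct coordinates \cite{BBL}, so this gas is not strongly Rayleigh.
\end{proof}

The following consequences are familiar at $\beta=2$.

\begin{cor}\label{MainCor}
Let $0<\beta\le2$, and let $N$ and $\mu$ be arbitrary.
\begin{enumerate}[(i)]
\item For every Borel set $A$, the count $\n(A)$ has the law of a sum of $N$ independent Bernoulli variables.
\item The gas is negatively associated. In particular, $\Cov(\n(A),\n(B))\le0$ for disjoint Borel sets $A$ and $B$.
\item If $f$ is a real Borel function with $\E\prod_j(1+|f(x_j)|)<\infty$, then the polynomial $z\mapsto\E\prod_j(z-f(x_j))$ has only real zeros.
\end{enumerate}
\end{cor}

\begin{proof}
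For (i), take $g=w$ on $A$ and $g=1$ elsewhere. This shows that $\E\,w^{\n(A)}$ has no zeros outside $(-\infty,0]$. As it equals $1$ at $w=1$, it is a product of $N$ factors $1-p_k+p_kw$ with $p_k\in[0,1]$.

For (ii) we use two results from \cite{BBL}. The first is that polarisation preserves stability. Here polarisation means replacing each power $z_k^l$ by $\binom Nl^{-1}e_l(z_{k,1},\dots,z_{k,N})$, where $e_l$ is the elementary symmetric polynomial. The second is that a $\{0,1\}$-valued random vector with a stable generating polynomial is negatively associated. The polarisation of \eqref{pgf} is the generating polynomial of a $\{0,1\}$-valued array whose row sums are distributed as $(\n(A_k))_k$. Nondecreasing functions of disjoint families of row sums are nondecreasing functions of disjoint sets of entries, which proves (ii).

For (iii), suppose first that $f$ is bounded. If $z\notin\R$, then Theorem \ref{MainTheorem} applies to $g=z-f$. In general we truncate $f$ at $\pm n$. The resulting monic polynomials converge coefficientwise, and a limit of real-rooted monic polynomials of degree $N$ is real-rooted.
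\end{proof}

\begin{rmk}
Negative association passes to limits in distribution, and so does the absence of zeros of $\E\,w^{\n(A)}$ in the slit disc $\{|w|<1\}\setminus(-1,0]$. In particular, for $\beta\le2$, counts of disjoint continuity sets are negatively associated for every scaling limit of gases of the form \eqref{gas}. This covers the $\mathsf{Sine}_\beta$, $\mathsf{Airy}_\beta$, hard edge and Hua--Pickrell processes, as well as every local limit point of the planar plasma.
\end{rmk}

\section{The log-gas on the line at arbitrary $\beta$}

For $\beta>2$ the counterexample above uses sets that alternate around the circle. In this section we show that a zero-free theorem holds at every $\beta$ provided the phase does not oscillate too much. For $\varphi\in\R^M$ define the \emph{cyclic variation}
\begin{equation*}
\mathsf V(\varphi)=\sum_{j=1}^M|\varphi_{j+1}-\varphi_j|,\qquad\varphi_{M+1}=\varphi_1.
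\end{equation*}
For a function $\varphi:\R\to\R$, let $\mathsf V(\varphi)$ be the supremum of this quantity over all vectors $(\varphi(x_j))_j$ with $x_1<\dots<x_M$.

\begin{thm}\label{LineTheorem}
Let $\beta>0$ and $N\geq 1$ be arbitrary, and let $\mu$ be carried by $\R$. Let $g=|g|e^{i\varphi}$ be a Borel function with $0<\E\prod_j|g(x_j)|<\infty$ and $\mathsf V(\varphi)<2\pi$. Then $\E\prod_jg(x_j)\ne0$.
\end{thm}

The constant $2\pi$ cannot be increased, as is seen by taking $N=1$ and two equal atoms with $g=\pm1$. By the Cayley transform, the theorem also holds on the circle.

Throughout this section the sites are real and increasing. By an \emph{arc} we mean a set of cyclically consecutive indices. We consider the following two statements, for all $0\le N\le M$, all $x_1<\dots<x_M$ and all $u\in\R^M$.
\begin{itemize}
\item[$(\mathrm A_M)$] $\Z_N(x;e^{u+it\mathbf 1_I})\ne0$ for every arc $I$ and every $t\in(-\pi,\pi)$.
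\item[$(\mathrm B_M)$] $\Z_N(x;e^{u+i\varphi})\ne0$ whenever $\mathsf V(\varphi)<2\pi$.
\end{itemize}

\begin{lem}\label{AtoB}
$(\mathrm A_M)$ implies $(\mathrm B_M)$.
\end{lem}

\begin{proof}
Fix $x$ and $N$, and let
\begin{equation*}
m(\varphi)=\inf_{u\in\R^M}\frac{|\Z_N(x;e^{u+i\varphi})|}{\Z_N(x;e^u)}.
\end{equation*}
This function is Lipschitz and does not change when a constant is added to $\varphi$. Let $U$ be the connected component of the open set $\{m>0\}$ that contains $0$.

Let $I$ be an arc. By $(\mathrm A_M)$, the partition function is a polynomial in a common factor $w$ of the activities in $I$, with all its zeros in $(-\infty,0]$. After normalisation at $w=1$ it is a product of $N$ factors $1-p+pw$ with $p\in[0,1]$. Hence $m(t\mathbf 1_I)\ge\cos^N(t/2)$ for $|t|<\pi$. So $U$ contains all the vectors $b\mathbf 1+t\mathbf 1_I$ with $b\in\R$ and $|t|<\pi$.

Bochner's tube theorem \cite[Theorem 2.5.10]{Hormander} states that a holomorphic function on $\R^M+iU$, with $U$ open and connected, extends holomorphically to $\R^M+i\operatorname{conv}(U)$. Applied to $\zeta\mapsto1/\Z_N(x;e^\zeta)$, it shows that $\Z_N(x;e^{u+i\varphi})\ne0$ for $\varphi\in\operatorname{conv}(U)$.

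Finally, write $\varphi=(\min\varphi)\mathbf 1+\int_{\min\varphi}^{\max\varphi}\mathbf 1_{\{\varphi>b\}}\,db$. If $\{\varphi>b\}$ consists of $k(b)$ maximal arcs, then $\mathsf V(\varphi)=\int 2k(b)\,db$. So $\varphi$ is a convex combination of vectors $(\min\varphi)\mathbf 1+\frac12\mathsf V(\varphi)\mathbf 1_I$, and these lie in $U$ when $\mathsf V(\varphi)<2\pi$.
\end{proof}

The next step is an induction on sites in the spirit of \cite{HL,CS}. Here one site is slid across a gap until it merges with a neighbour.

\begin{lem}\label{BtoA}
If $(\mathrm B_m)$ holds for all $m<M$, then $(\mathrm A_M)$ holds.
\end{lem}

\begin{proof}
The claim is immediate if $N\in\{0,M\}$, if $I$ contains all the sites, or if $|I|\le1$. In the last case the partition function is affine in $e^{it}$ with nonnegative coefficients. We exclude these cases, and by conjugation we may take $t\in[0,\pi)$.

A map $x\mapsto-1/(x-b)$, with $b\in\R$ not a site, preserves the cyclic order. As in \eqref{mobius}, it only multiplies the activities by positive constants. So we may assume that $I$ is an initial segment. Label the sites as
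\begin{equation*}
y_1<\dots<y_l<\xi<y_{l+1}<\dots<y_m,\qquad m=M-1,\quad1\le l<m,
\end{equation*}
where $I$ consists of $y_1,\dots,y_l$ and $\xi$. The activity $z_j$ of $y_j$ has argument $t$ for $j\le l$ and $0$ for $j>l$. The activity $z_0$ of $\xi$ has argument $t$. The partition function is $A+z_0B(\xi)$, where
\begin{equation*}
A=\Z_N(y;z),\qquad B(\xi)=\Z_{N-1}\Big(y;\big(|\xi-y_j|^\beta z_j\big)_{j\le m}\Big).
\end{equation*}
We now let $\xi$ vary in the closed interval $[y_l,y_{l+1}]$. By hypothesis, $A\neq0$ and $B(\xi)\ne0$; at the endpoints one site drops out of $B$. Let $\theta(\xi,t)$ be the continuous argument of $B(\xi)/A$ with $\theta(\xi,0)=0$. It suffices to prove that
\begin{equation}\label{angle}
|\theta(\xi,t)+t|<\pi.
\end{equation}

\emph{The endpoints.} For $k\in\{l,l+1\}$, the quantity $A+z_0B(y_k)$ is the partition function on the sites $y$ with $z_k$ replaced by $z_k+z_0$. The arguments of these activities decrease from $t$ to $0$, so their cyclic variation is $2t<2\pi$. By $(\mathrm B_m)$, $A+z_0B(y_k)\ne0$ for every value of $|z_0|$. Hence $\theta(y_k,t)+t$ is never an odd multiple of $\pi$ for $t\in[0,\pi)$. By continuity in $t$, \eqref{angle} holds at both endpoints.

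\emph{Monotonicity.} It remains to show that $\theta$ is nondecreasing in $\xi$. Let $\langle\cdot\rangle$ denote the normalised complex expectation associated with $B(\xi)$, and let $\chi_J=\sum_{j\in J}\chi_j$. Then
\begin{equation*}
\partial_\xi\theta=\beta\im\sum_j\frac{\langle\chi_j\rangle}{\xi-y_j}.
\end{equation*}
The vector $\big((\xi-y_j)^{-1}\big)_j$ is a positive combination of the vectors $\mathbf 1_{[k,l]}$ with $k\le l$ and $-\mathbf 1_{[l+1,k]}$ with $k>l$. So it is enough to prove that
\begin{equation}\label{signs}
\im\langle\chi_{[k,l]}\rangle\ge0,\qquad\im\langle\chi_{[l+1,k]}\rangle\le0.
\end{equation}
Let $J$ be one of these intervals, and let $b_J(w)$ be the polynomial obtained from $B(\xi)$ by multiplying the activities in $J$ by $w$. If $w_1,w_2,\dots$ are its zeros, then
\begin{equation*}
\langle\chi_J\rangle=\frac{b_J'(1)}{b_J(1)}=\sum_r\frac1{1-w_r}.
\end{equation*}
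The arguments of the new activities are constant on each of at most three arcs, so their cyclic variation is twice their oscillation. If $J=[k,l]$ and $\arg w\in(-\pi,0]$, this oscillation is at most $\max(t,|\arg w|)<\pi$. By $(\mathrm B_m)$, all $w_r$ then satisfy $\im w_r\ge0$, which gives the first inequality in \eqref{signs}. If $J=[l+1,k]$, the same bound holds for $\arg w\in[0,\pi)$. Then $\im w_r\le0$, which gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LineTheorem}]
The statement $(\mathrm B_1)$ is trivial, so Lemmas \ref{AtoB} and \ref{BtoA} give $(\mathrm B_M)$ for all $M$. Choose $\tau>1$ with $\tau\mathsf V(\varphi)<2\pi$ and apply Lemma \ref{approximation} with $\mathfrak X=\R$.
\end{proof}

\begin{cor}\label{LineCor}
Let $\beta>0$ and $N\geq1$ be arbitrary, and let $\mu$ be carried by $\R$.
\begin{enumerate}[(i)]
\item The number of particles in any interval has the law of a sum of $N$ independent Bernoulli variables.
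\item Let $f:\R\to\R$ be monotone, or nonincreasing to the left of some point and nondecreasing to its right. If $\E\prod_j(1+|f(x_j)|)<\infty$, then $z\mapsto\E\prod_j(z-f(x_j))$ has only real zeros.
\end{enumerate}
\end{cor}

\begin{proof}
The proofs of Corollary \ref{MainCor} (i) and (iii) apply, because for the phases that occur there $\mathsf V(\varphi)=2(\sup\varphi-\inf\varphi)$.
\end{proof}

\begin{rmk}
Taking $f(x)=x$, we see that the mean characteristic polynomial of every $\beta$-ensemble is real-rooted whenever it exists. Now let $\mathbf H$ have the generalized Cauchy eigenvalue distribution given by \eqref{cauchy}, and take $f(x)=|x|^{2k}$ with $0\le k<s+\frac12$. Then $\E\det(z-|\mathbf H|^{2k})$ is real-rooted for every $\beta>0$. The coefficient of $z^{N-1}$ in this polynomial is $-\E\Tr|\mathbf H|^{2k}$, the type of moment studied in \cite{ABGS} for $\beta=2$. The other coefficients are its multi-point analogues.
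\end{rmk}

\section{The large $N$ fluctuations on the sphere}

Let $\sigma$ be the uniform probability measure on the unit sphere $\mathbb S^2\subset\R^3$. The one-component plasma on the sphere is the law of $N\geq2$ points $p_1,\dots,p_N$ with density proportional to $\prod_{i<j}|p_i-p_j|^\beta$ with respect to $\sigma^{\otimes N}$. Under stereographic projection it becomes the planar analogue of the Cauchy ensemble, namely \eqref{gas} with
\begin{equation*}
\mu(dx)=(1+|x|^2)^{-\kappa}\,d^2x,\qquad\kappa=\frac\beta2(N-1)+2.
\end{equation*}
Corollary \ref{MainCor} therefore applies to it when $\beta\le2$, in which case also $\kappa\ge\beta N/2$. Distances and lengths below are geodesic, except that $|\cdot|$ denotes the norm of $\R^3$. Our result on fluctuations is the following.

\begin{thm}\label{SphereTheorem}
Let $0<\beta\le2$.
\begin{enumerate}[(i)]
\item \emph{(Perimeter law.)} If $A\subset\mathbb S^2$ is bounded by finitely many piecewise smooth curves of total length $\ell$, then
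\begin{equation*}
\Var\n(A)\le\frac{\ell\sqrt N}{2\pi\sqrt{2\beta}}.
\end{equation*}
If $A$ is a cap of radius $r\in[N^{-1/2},\frac\pi2]$ and $R=r\sqrt N$, then
\begin{equation*}
\frac R{110}\le\Var\n(A)\le\frac R{\sqrt{2\beta}}.
\end{equation*}
\item \emph{(Decay of correlations.)} If $A$ and $B$ are Borel sets at distance at least $d>0$, then
\begin{equation*}
0\le-\Cov\big(\n(A),\n(B)\big)\le\frac{2\pi^2\sigma(A)}{\beta d^2}.
\end{equation*}
\item \emph{(Limit theorems.)} Consider any sequence of values of $N$ and of caps $A$ as in (i) along which $R\to\infty$. Write $\nu=\E\,\n(A)$ and $v=\Var\n(A)$. Then
\begin{equation*}
\sup_{m\in\mathbb Z}\left|\sqrt{2\pi v}\;\Prob\big(\n(A)=m\big)-e^{-(m-\nu)^2/(2v)}\right|\longrightarrow0,
\end{equation*}
and for every $\alpha\in(\frac12,1)$ and either choice of sign,
\begin{equation*}
-\log\Prob\Big(\pm\big(\n(A)-\nu\big)\ge R^\alpha\Big)\sim\frac{R^{2\alpha}}{2v}\asymp R^{2\alpha-1}.
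\end{equation*}
\end{enumerate}
\end{thm}

We deduce the theorem from two propositions. The first is a sum rule valid at every $\beta$. It is known in the physics literature, see for instance \cite{CLWH}, and we include a proof. The second is where Theorem \ref{MainTheorem} enters: it turns the truncated pair correlation into a probability measure, whose second moment the sum rule then determines.

\begin{prop}[Sum rule]\label{sumrule}
For every $\beta>0$ we have $\E\big|\sum_jp_j\big|^2=2N/\kappa$.
\end{prop}

\begin{prop}[The screening pair]\label{pair}
Let $0<\beta\le2$. There is a rotation invariant pair $(X,Y)$ of random points of $\mathbb S^2$ such that for all bounded Borel functions $f_1$ and $f_2$,
\begin{equation}\label{covariance}
\Cov\Big(\sum_jf_1(p_j),\sum_jf_2(p_j)\Big)=\frac N2\,\E\Big[\big(f_1(X)-f_1(Y)\big)\big(f_2(X)-f_2(Y)\big)\Big].
\end{equation}
The pair is exchangeable, and the distance $\mathsf d$ between $X$ and $Y$ satisfies
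\begin{equation}\label{dbounds}
\E\,\mathsf d^2\le\frac{2\pi^2}{\beta N},\qquad\Prob\big(\mathsf d\ge N^{-1/2}\big)\ge\frac34.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{SphereTheorem} assuming Propositions \ref{sumrule} and \ref{pair}]
By rotation invariance, conditionally on $\mathsf d$ the pair $(X,Y)$ is the image of a fixed pair under a Haar distributed rotation. By \eqref{covariance},
\begin{equation*}
\Var\n(A)=\frac N2\,\Prob\big(\mathbf 1_A(X)\ne\mathbf 1_A(Y)\big).
\end{equation*}

\emph{Part (i).} If $\mathbf 1_A(X)\ne\mathbf 1_A(Y)$, then a shortest arc from $X$ to $Y$ meets $\partial A$. Poincar\'e's formula \cite{Santalo} states that a curve of length $d$, rotated by a Haar distributed rotation, meets a fixed curve of length $\ell$ on average $d\ell/(2\pi^2)$ times. Hence, by \eqref{dbounds},
\begin{equation*}
\Var\n(A)\le\frac{N\ell\,\E\,\mathsf d}{4\pi^2}\le\frac{\ell\sqrt N}{2\pi\sqrt{2\beta}}.
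\end{equation*}
For a cap we have $\ell\le2\pi r$, which gives the stated upper bound.

For the lower bound, let $\gamma(d)$ be the $\sigma$-measure of the symmetric difference of two caps of radius $r$ whose centres are at distance $d$. Then $\Var\n(A)=\frac N2\E\gamma(\mathsf d)$. Recall that a cap of radius $\rho$ has measure $\sin^2(\rho/2)$. If $r\le d\le\pi$, then each of the two caps contains a cap of radius $r/2$ whose interior is disjoint from the other one. So $\gamma(d)\ge2\sin^2(r/4)\ge r^2/(2\pi^2)$. If $0<d<r$, let $k=\lceil r/d\rceil\le2r/d$. Then $kd\in[r,\pi]$, and $k\gamma(d)\ge\gamma(kd)$ by the triangle inequality for symmetric differences. In both cases
\begin{equation*}
\gamma(d)\ge\frac{r\min(r,d)}{4\pi^2}.
\end{equation*}
Since $r\ge N^{-1/2}$, \eqref{dbounds} gives $\Var\n(A)\ge3R/(32\pi^2)\ge R/110$.

\emph{Part (ii).} By \eqref{covariance} and exchangeability, $-\Cov(\n(A),\n(B))=N\,\Prob(X\in A,\,Y\in B)$. The point $X$ is uniform and independent of $\mathsf d$, so this is at most $N\sigma(A)\Prob(\mathsf d\ge d)$. Now apply Chebyshev's inequality and \eqref{dbounds}.

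\emph{Part (iii).} By Corollary \ref{MainCor}, $\n(A)$ is a sum of independent Bernoulli variables, with parameters $\pi_1,\dots,\pi_N$ say. By (i), $v=\sum_k\pi_k(1-\pi_k)\asymp R\to\infty$. So $(\n(A)-\nu)/\sqrt v$ converges to a standard Gaussian by Lindeberg's theorem. Moreover, for $|t|\le\pi$,
\begin{equation*}
\big|\E e^{it\n(A)}\big|^2=\prod_k\Big(1-4\pi_k(1-\pi_k)\sin^2\frac t2\Big)\le e^{-4vt^2/\pi^2}.
\end{equation*}
The local limit theorem follows by Fourier inversion and dominated convergence.

Finally, let $\Lambda(t)=\log\E e^{t(\n(A)-\nu)}$. Then $\Lambda(0)=\Lambda'(0)=0$ and
\begin{equation*}
\Lambda''(t)=\sum_k\frac{\pi_k(1-\pi_k)e^t}{(1-\pi_k+\pi_ke^t)^2}\in\big[e^{-|t|}v,\,e^{|t|}v\big].
\end{equation*}
Put $y=R^\alpha$ and $b=y^2/v$, so that $b\to\infty$ and $y/v\to0$. It follows that $b^{-1}\Lambda(ty/v)\to t^2/2$ for every real $t$. By the G\"artner--Ellis theorem \cite{DZ}, the variables $(\n(A)-\nu)/y$ satisfy a large deviation principle with speed $b$ and rate function $t^2/2$. This is the last assertion.
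\end{proof}

\begin{proof}[Proof of Proposition \ref{sumrule}]
We substitute $x_j\mapsto e^tx_j$ in the planar integral defining $T$. The interaction and the Jacobian together produce the factor $e^{tN\kappa}$. We also have
\begin{equation*}
\frac{e^{-t}+e^t|x|^2}{1+|x|^2}=\cosh t+h\sinh t,\qquad h=\frac{|x|^2-1}{|x|^2+1},
\end{equation*}
where $h$ is the height of the corresponding point of the sphere. Hence
\begin{equation*}
\E\prod_j(\cosh t+h_j\sinh t)^{-\kappa}=1\qquad\text{for all }t\in\R.
\end{equation*}
Now $\log(\cosh t+h\sinh t)=th+\frac{t^2}2(1-h^2)+O(t^3)$, and $\E h_j^2=\frac13$. The coefficient of $t^2$ therefore gives $\kappa^2\,\E(\sum_jh_j)^2=\frac23\kappa N$. By rotation invariance the same holds for all three coordinates, and we sum over them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pair}]
Let $\rho_2$ be $N(N-1)$ times the density of $(p_1,p_2)$ with respect to $\sigma\otimes\sigma$, and let $k=N^2-\rho_2$. The function $k$ is continuous, symmetric and rotation invariant. For disjoint $A$ and $B$, its integral over $A\times B$ equals $-\Cov(\n(A),\n(B))$, which is nonnegative by Corollary \ref{MainCor}. Hence
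\begin{equation*}
0\le k\le N^2,\qquad\int k(p,q)\,\sigma(dq)=N^2-N(N-1)=N.
\end{equation*}
Let $(X,Y)$ have density $k/N$. The covariance on the left of \eqref{covariance} equals
\begin{equation*}
N\int f_1f_2\,d\sigma-\iint f_1(p)f_2(q)\,k(p,q)\,\sigma(dp)\sigma(dq),
\end{equation*}
and by the symmetry of $k$ this equals the right-hand side.

We apply \eqref{covariance} to the three coordinate functions. By Proposition \ref{sumrule},
\begin{equation*}
\E|X-Y|^2=\frac2N\,\E\Big|\sum_jp_j\Big|^2=\frac4\kappa\le\frac8{\beta N}.
\end{equation*}
Since $\mathsf d\le\frac\pi2|X-Y|$, this gives the first bound in \eqref{dbounds}. For the second, $k\le N^2$ gives
\begin{equation*}
\Prob\big(\mathsf d<N^{-1/2}\big)\le N\sin^2\left(\frac{1}{2\sqrt N}\right)\le\frac14.\qedhere
\end{equation*}
\end{proof}

\end{document}
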